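\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\alb}{\operatorname{alb}}

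\begin{document}

\title[Periodic subvarieties of threefolds]
{Periodic subvarieties of birational maps of threefolds with dynamical degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a birational self-map of a threefold in characteristic zero with first dynamical degree one. We prove that either $f$ has a non-constant invariant rational function, or its proper invariant subvarieties all lie in one proper closed subset. This is the conjecture of Bell and Ghioca in dimension three. The main step also shows that a non-autonomous discrete Painlev\'e equation has only finitely many algebraic solutions which are not of Riccati type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is algebraically closed of characteristic zero.

Let $f:X\dashrightarrow X$ be a birational self-map of a smooth projective variety of dimension $d$. Its \emph{first dynamical degree} is
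$$\lambda_1(f):=\lim_{n\to\infty}\big((f^n)^*H\cdot H^{d-1}\big)^{1/n},$$
where $H$ is ample. An \emph{invariant function} is a non-constant rational function $\varphi$ with $\varphi\circ f=\varphi$. A closed subset is \emph{invariant} if $f$ restricts to a dominant rational self-map of it. The irreducible components of invariant closed subsets are the \emph{periodic} subvarieties.

The general level sets of an invariant function are invariant. Bell and Ghioca conjectured that, when $\lambda_1(f)=1$, there is no other reason for invariant subvarieties to be dense.

\begin{conjecture}[{\cite[Conjecture 1.3]{BG}}]\label{conj}
Assume $\lambda_1(f)=1$. Then exactly one of the following holds.
\begin{enumerate}
\item $f$ has an invariant function.
\item Some proper closed subset of $X$ contains every proper invariant closed subset.
\end{enumerate}
\end{conjecture}

\begin{remark}
Conjecture \ref{conj} was proposed as a strengthening of the Zariski dense orbit conjecture. It is the birational form of the dynamical Dixmier--Moeglin problem of Bell, Rogalski and Sierra \cite[Conjecture 8.5]{BRS}. It is known for surfaces, by \cite{Can,DF,Xie}, and for automorphisms of semi-abelian varieties; see \cite[Theorems 1.6 and 3.2]{BG}. Kamensky and Moosa \cite{KM} treat isotrivial systems. In any dimension, a map without invariant functions has finitely many periodic hypersurfaces \cite{Can,BRS}. On a threefold the question is therefore about periodic points and periodic curves.
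\end{remark}

Our main results are Theorems \ref{main} and \ref{main-painleve}.

\begin{theorem}\label{main}
Conjecture \ref{conj} holds when $\dim X\le 3$.
\end{theorem}

We do not settle the conjecture in dimension four or more. Its converse, predicted in \cite[Conjecture 1.5]{BG}, fails for threefolds; see Remark \ref{rmk-converse}.

The difficult case of Theorem \ref{main} is that of the discrete Painlev\'e equations. In Sakai's description \cite{Sak}, such an equation is a family of generalized Halphen surfaces $S_t$ over a curve, together with isomorphisms $S_t\to S_{g(t)}$ whose action on the Picard lattice has infinite order. We call it \emph{non-autonomous} if the automorphism $g$ of the curve has infinite order and no multiple of $-K$ moves on the generic fibre. This is so for the additive, multiplicative and elliptic equations with non-torsion step. An \emph{algebraic solution} is an invariant irreducible multisection not contained in the anticanonical divisor. It is of \emph{Riccati type} if it lies on the $(-2)$-curves of the generic fibre.

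To count solutions, we construct a divisor of controlled degree which is very singular along all the solutions in a given finite set. The adjunction formula and the Hodge index theorem on the generic fibre then bound the size of the set. The construction uses no bound on the degrees, heights or periods of the solutions.

\begin{theorem}[cf.~Theorem \ref{thm-parabolic}]\label{main-painleve}
A non-autonomous discrete Painlev\'e equation over $\C$ has only finitely many algebraic solutions which are not of Riccati type. The number stays finite if the solutions of all iterates of the equation are included.
\end{theorem}

The differential analogue of Theorem \ref{main-painleve} is false: for Picard's parameters, the sixth Painlev\'e equation has infinitely many such solutions \cite{Maz}.

The reduction to a family of surfaces over a curve comes from the following statement, which holds in any dimension. For surfaces it follows from \cite{Giz,DF}.

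\begin{theorem}\label{main-translation}
Let $f$ be a birational self-map of a complex variety $X$ of positive dimension, with $\lambda_1(f)=1$ and with no invariant function. After replacing $f$ by an iterate, there are a connected commutative algebraic group $G\ne0$, an element $a$ generating a dense subgroup of $G$, and a dominant rational map $\pi:X\dashrightarrow G$ such that $\pi\circ f=\pi+a$.
\end{theorem}

Several of our tools adapt known ideas. The determinant in Lemma \ref{lem-det} is a relative of the extactic determinant of a vector field \cite{Per}. Proposition \ref{prop-zero} is modelled on the zero estimates of transcendence theory \cite{Phi}. Proposition \ref{prop-gap} combines chains of curves \cite[IV.4]{Kol} with the principle that small Seshadri constants give fibrations \cite{EKL,HK}. Jet estimates of a similar kind appear in recent work on Calabi--Yau varieties and on non-vanishing \cite{Xu,Jet}. The method of Section \ref{sec-surfaces} is that of Diller and Favre \cite{DF}; see \cite{Mas,AX} for earlier work on non-autonomous maps.

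\section{Preliminaries}

We work over $\C$ until Section \ref{sec-final}.

\begin{notation}
The following conventions are in force from now on.
\begin{itemize}
\item A \emph{model} of $X$ is a smooth projective variety birational to $X$. We identify a divisor class on a model with its pullbacks to higher models. Thus $f^*D$ is the pullback to a model on which $f$ is resolved. This operation preserves nefness and intersection numbers, and it commutes with iteration.

\item We write $D\le D'$ if $D'-D$ is pseudo-effective. If $P,Q$ are nef and $P$ is big, Siu's inequality \cite[Theorem 2.2.15]{Laz} gives
\begin{equation}\label{siu}
Q\le d\,\frac{Q\cdot P^{d-1}}{P^d}\,P\le \frac{\vol(P+Q)}{P^d}\,P .
\end{equation}

\item We fix a countable algebraically closed field $k_0\subset\C$ over which the given models, maps and line bundles are defined. A complex point is \emph{generic} if it lies on no proper subvariety defined over $k_0$. Any two generic points are conjugate under $\operatorname{Aut}(\C/k_0)$. A curve through a generic point moves in a covering family, so pseudo-effective classes have non-negative degree on it.

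\item For $P$ nef and big, $\varepsilon(P):=\inf_C P\cdot C/\mult_xC$ is the Seshadri constant at a generic point $x$.

\item For a big class $D$ and a finite set $\Sigma$ of generic points, we put
$$w(D;\Sigma):=\sup\{\min_{x\in\Sigma}\mult_xG \mid G\equiv D \text{ an effective $\R$-divisor}\}.$$
We write $w(D)$ if $\Sigma$ is one point. Equivalently, $w(D;\Sigma)$ is the largest $a$ such that $D\ge a\sum_{x\in\Sigma}E_x$, where the $E_x$ are the exceptional divisors of the blowup of $\Sigma$. It is monotone and homogeneous in $D$. For $P$ nef and big, we have
$$\varepsilon(P)\le (P^d)^{1/d}\le w(P).$$

\item The map $f$ is \emph{primitive} if no subfield $E\subset\C(X)$ with $f^*E=E$ has transcendence degree strictly between $0$ and $d$.
\end{itemize}
\end{notation}

If an iterate of $f$ has an invariant function, then so has $f$, as one sees by taking symmetric functions. We quote three results.

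\begin{theorem}\label{thm-quoted}
Let $f$ be a birational self-map of a smooth projective variety $X$ with no invariant function.
\begin{enumerate}
\item \textup{(\cite[Th\'eor\`eme 4.1]{AC})} The orbit of a generic point is dense.
\item \textup{(\cite{Can}; see also \cite{BMT})} There are only finitely many periodic hypersurfaces.
\item \textup{(\cite[main Theorem and Corollary B]{BMS})} If $f\times f$ has an invariant function on $X\times X$, then there is a dominant equivariant rational map $(X,f)\dashrightarrow(Y,g)$, where $\dim Y>0$ and $g$ is an element of an algebraic group acting on $Y$.
\end{enumerate}
\end{theorem}

The next lemma is the usual leading term estimate along a moving curve.

\begin{lemma}\label{lem-leading}
Let $C\subset X$ be an irreducible curve through a generic point, $\Sigma\subset C$ a finite set, and $G$ any effective $\R$-divisor. Then
$$G\cdot C\ge\sum_{x\in\Sigma}(\mult_xG-\mult_CG)\mult_xC .$$
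\end{lemma}

\begin{proof}
We may assume that $G$ is a prime divisor, with equation $s$. Put $\mu:=\mult_CG$. Spread out the normalization $\nu:\widetilde C\to X$ over $k_0$. The evaluation map of the resulting family is dominant, hence smooth at a general point of $\widetilde C$. So a general one-parameter deformation $\nu_t$ in this family satisfies
$$\nu_t^*s=t^\mu s_0+O(t^{\mu+1}),\qquad 0\ne s_0\in H^0(\widetilde C,\nu^*G).$$
If $s\in\mathfrak m_x^a$, then $\nu_t^*s\in(t,\nu^*\mathfrak m_x)^a$, and hence $s_0\in(\nu^*\mathfrak m_x)^{a-\mu}$. The ideal $\nu^*\mathfrak m_x$ has colength $\mult_xC$. The lemma follows by counting the zeros of $s_0$.
\end{proof}

\begin{lemma}\label{lem-slope}
Let $X$ be smooth projective of dimension $d$, and let $A$ be a nef $\Q$-divisor such that $M:=K_X+A$ is pseudo-effective. Let $\cN$ be a line bundle. Suppose that a non-zero section of $\Omega_X^{\otimes j}\otimes\cN$ vanishes to order at least $a_x$ at each point $x$ of a finite set $\Sigma$. Then
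$$\cN+jM\ge\sum_{x\in\Sigma}(a_x-dj)E_x .$$
\end{lemma}

\begin{proof}
Let $\widetilde X$ be the blowup of $\Sigma$, and let $\alpha$ be a movable curve class on it. After adding a small ample class to $A$, we can represent $A$ by a small multiple $\Delta$ of a smooth divisor on $\widetilde X$. Then $K_{\widetilde X}+\Delta$ is pseudo-effective. By \cite[Theorem 1.3]{CP}, every quotient of the orbifold cotangent bundle of $(\widetilde X,\Delta)$ has non-negative degree on the pullback of $\alpha$. This bundle, which lives on a finite cover, contains the pullback of $\Omega_{\widetilde X}$, and its determinant is the pullback of $K_{\widetilde X}+\Delta$. In the limit we get
$$\mu_{\alpha,\max}(\Omega_{\widetilde X})\le (K_{\widetilde X}+A)\cdot\alpha=\Big(M+(d-1)\sum E_x\Big)\cdot\alpha .$$
The maximal slope is additive on tensor products \cite{GKP}, and the section embeds $\cO(\sum a_xE_x)\otimes\cN^{-1}$ in $\Omega_{\widetilde X}^{\otimes j}$. So the required inequality holds against every $\alpha$, which suffices by \cite{BDPP}.
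\end{proof}

The following construction gives a single tensor which vanishes to high order along many invariant subvarieties at once.

\begin{lemma}\label{lem-det}
Let $\phi_k:Y\to Y'$ be finitely many morphisms of smooth varieties. Let $\cL$ be a line bundle on $Y'$, and let $V\subset H^0(Y',\cL)$ have dimension $R>0$. Suppose that, for some $y\in Y$, no non-zero $s\in V$ has order greater than $T$ at all the points $\phi_k(y)$. Then there are $j\le RT$, indices $k_1,\dots,k_R$ and a non-zero section $W$ of
$$\Omega_Y^{\otimes j}\otimes\phi_{k_1}^*\cL\otimes\dots\otimes\phi_{k_R}^*\cL$$
with the following property. Let $Z\subset Y$ and $Z'\subset Y'$ be closed subsets with $\phi_k(Z)\subset Z'$ for all $k$. If the sections in $V$ of order at least $\tau$ along $Z'$ form a subspace of dimension at least $R/2$, then $W$ has order at least $R(\tau-T)/2$ along $Z$.
\end{lemma}

\begin{proof}
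Let $\mathcal E:=\bigoplus_kJ^T(\phi_k^*\cL)$ be the sum of the bundles of $T$-jets. The map $V\otimes\cO_Y\to\mathcal E$ is injective at $y$, so its top exterior power is a non-zero section of $\bigwedge^R\mathcal E$. If $s$ has order at least $\tau$ along $Z'$, then its image in $\mathcal E$ has order at least $\tau-T$ along $Z$. Computing in a basis of $V$ adapted to $Z'$ gives the stated vanishing.

The jet filtrations induce a filtration of $\bigwedge^R\mathcal E$ by subbundles, whose quotients are direct summands of bundles of the displayed form. Take the smallest step containing our section, and let $W$ be its image in the corresponding quotient.
\end{proof}

\begin{remark}\label{rmk-restrict}
We shall restrict $W$ to a smooth fibre $Y_0$ of a fibration, on which it is not identically zero. The bundle $\Omega_Y|_{Y_0}$ is an extension of $\Omega_{Y_0}$ by a trivial bundle. Passing once more to a graded piece, we may replace $\Omega_Y^{\otimes j}|_{Y_0}$ by $\Omega_{Y_0}^{\otimes j'}$ with $j'\le j$, and no order of vanishing decreases.
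\end{remark}

\section{Multiplicities along an orbit}

This section gives two upper bounds for $w$ when the polarization is almost preserved by $f$. Throughout, $f$ is a birational self-map of a smooth projective variety $X$ of dimension $d\ge1$, the $\Q$-divisor $P$ is nef and big, and $b\ge1$.

\begin{proposition}\label{prop-zero}
Suppose that $f$ has no invariant function. Let $\kappa$ be a positive integer such that $(f^k)^*P\le bP$ for $|k|\le d\kappa$, and such that
$$\theta:=2(P^d/\kappa)^{1/d}<\varepsilon(P).$$
Then $w(P;\{f^k(y):|k|\le d\kappa\})\le db\theta$ for every generic point $y$.
\end{proposition}

\begin{proof}
Blow up $\kappa$ consecutive points $y_j$ of a generic orbit. The class $P-\theta\sum E_{y_j}$ has negative top self-intersection, so some irreducible curve $C$ satisfies $P\cdot C<\theta\sum\mult_{y_j}C$. As $\theta<\varepsilon(P)$, this curve contains at least two of the $y_j$. By conjugation, there is $l>0$ with the following property. For every generic $z$, there is an irreducible curve $C_z$ through $z$ and $f^l(z)$ with
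$$P\cdot C_z<\theta\sum_{|j|<\kappa}\mult_{f^j(z)}C_z .$$

Let $G\equiv P$ be effective, with multiplicity at least $a$ at $f^k(y)$ for $|k|\le d\kappa$. For $0\le i\le d$, let $U_i$ be the set of generic points $z$ such that
$$\mult_{f^k(z)}G\ge a-ib\theta\quad\text{for } |k|\le(d-i)\kappa ,$$
and let $Z_i$ be its closure. Then $y\in Z_0\subset\dots\subset Z_d$.

Let $z\in U_i$ with $i<d$, and let $|k|\le(d-i-1)\kappa$. We have $P\cdot f^k(C_z)\le bP\cdot C_z$. Lemma \ref{lem-leading} then gives $\mult_{f^k(C_z)}G\ge a-(i+1)b\theta$. Hence $C_z\subset Z_{i+1}$.

Suppose $\dim Z_{i+1}=\dim Z_i$. A component $Z$ of $Z_i$ of top dimension is then a component of $Z_{i+1}$. So $C_z\subset Z$ for a dense set of $z\in Z$, and therefore $f^l(Z)=Z$. Since $Z$ contains a generic point, $Z=X$ by Theorem \ref{thm-quoted}\,(1). It follows that $Z_d=X$, whence $a\le db\theta$.
\end{proof}

\begin{proposition}\label{prop-gap}
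If $f$ is primitive and $f^*P\le bP$, then $w(P)\le 2db^d\varepsilon(P)$.
\end{proposition}

\begin{proof}
Let $\theta>\varepsilon(P)$. A \emph{$\theta$-curve at} a generic point $z$ is an irreducible curve $C\ni z$ with $P\cdot C\le\theta\mult_zC$. Call a subvariety $Y$ through a generic point \emph{$\theta$-closed} if it contains all the $\theta$-curves at its very general points.

Start from $Y_0=\{x\}$ with $x$ generic. If $Y_i$ is not $\theta$-closed, then a family of $\theta$-curves at very general points of $Y_i$ sweeps out an irreducible $Y_{i+1}\supsetneq Y_i$. After at most $d$ steps we reach a $\theta$-closed subvariety $Y$, which we call an \emph{end} of $x$. By Lemma \ref{lem-leading}, every effective $G\equiv P$ satisfies
\begin{equation}\label{eq-end}
\mult_YG\ge\mult_xG-d\theta .
\end{equation}

If $z$ is a very general point of a $\theta$-closed subvariety, then by induction on $i$ all ends of $z$ lie in that subvariety. Apply this to an end $Y$ of least dimension. It shows that $Y$ is the only end of each of its very general points. By conjugation, each generic point $x$ has a unique end $Y_\theta(x)$. It is defined over $k_0(x)$. So $x\mapsto[Y_\theta(x)]$ is a rational map to a Chow variety, and its general fibres are the $Y_\theta(x)$. Their dimension $r(\theta)\ge1$ is non-decreasing in $\theta$.

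The map $f$ sends $\theta$-curves to $b\theta$-curves. Hence both $f(Y_\theta(x))$ and $Y_\theta(f(x))$ lie in $Y_{b\theta}(f(x))$. One of the numbers $\theta=2b^i\varepsilon(P)$, $0\le i<d$, satisfies $r(\theta)=r(b\theta)$. For this $\theta$, the map $f$ permutes the $Y_\theta(x)$. By primitivity $Y_\theta(x)=X$, and \eqref{eq-end} gives $w(P)\le d\theta$.
\end{proof}

\section{Translation quotients: Proof of Theorem \ref{main-translation}}

In this section, $c$ denotes positive constants which depend only on $d$ and may change from line to line. We first choose an almost invariant polarization which has bounded volume and which controls the canonical class.

\begin{lemma}\label{lem-polarization}
Let $f$ be primitive and of infinite order, with $\lambda_1(f)=1$. For every $\kappa\ge1$ there are
\begin{itemize}
\item models $X'$, $X''$ and morphisms $\phi_k:X''\to X'$ representing $f^k$ for $|k|\le2d\kappa$,
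\item a nef and big $\Q$-divisor $P$ on $X'$, and
\item a big $\Q$-divisor $M$ on $X''$ such that $M-K_{X''}$ is nef,
\end{itemize}
with the following properties.
\begin{enumerate}
\item $\phi_k^*P\le cP$ and $\phi_k^*P\le3M$.
\item $1\le P^d\le c$, $\ \varepsilon(P)\ge1/c$ and $w(P)\le c$.
\item $w(M;\Sigma)\le c\,w(P;\Sigma)$ for every finite set $\Sigma$ of generic points.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be ample. We have $\lambda_1(f^{-1})\le\lambda_1(f)^{d-1}=1$, so \eqref{siu} gives $(f^j)^*H\le e^{o(|j|)}H$ as $j\to\pm\infty$. Choose a positive rational $q<1$ with $q^{-4d\kappa}\le2$, and put
$$L:=\sum_{|j|\le n}q^{|j|}(f^j)^*H .$$
For $n\gg1$,
$$(f^{\pm1})^*L\le q^{-1}L+q^n(f^{\pm(n+1)})^*H\le q^{-2}L .$$
Hence $(f^k)^*L\le2L$ for $|k|\le2d\kappa$.

Consider $M_t:=K+tL$ on a model carrying $L$. Its volume and its pseudo-effectivity do not change on passing to a higher model. Let $t_0$ be the least $t\ge0$ for which $M_t$ is pseudo-effective. Let $t>2t_0$ be rational, so that $tL\le2M_t$. By Fujita approximation \cite[Theorem 11.4.4]{Laz}, there is a nef $P\le M_t$ on a model $X'$ with $2P^d\ge\vol(M_t)$. Choose $X''$ resolving the maps $f^k$, and put $M:=K_{X''}+tL$. Then
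$$\phi_k^*P\le\phi_k^*K_{X'}+2tL\le K_{X''}+2tL\le3M .$$
So $\vol(P+\phi_k^*P)\le2\cdot4^dP^d$, and \eqref{siu} gives (1). Proposition \ref{prop-gap} now shows that $w(P)\le c\,\varepsilon(P)$. For (2), it therefore suffices to find $t$ with $2\le\vol(M_t)\le c$. By continuity, it is enough to find one $t>2t_0$ with $\vol(M_t)\le c$.

If $t_0=0$, then any small $t$ will do. Indeed $X$ is not of general type, because $f$ has infinite order. If $t_0>0$, take $t\le3t_0$. On $X'$ we have
$$K+\tfrac13P\le\tfrac43(K+\tfrac t4L),$$
so $K+P/3$ is not pseudo-effective. By \cite{BDPP}, it is negative on some curve $C$ through a generic point. The theorem of Miyaoka and Mori \cite[Theorem II.5.8]{Kol} gives a rational curve through this point whose $P$-degree is at most $2d\,P\cdot C/(-K\cdot C)\le6d$. Thus $\varepsilon(P)\le6d$, and $\vol(M_t)\le 2w(P)^d\le c$.

For (3), let $a<w(M;\Sigma)$. For some $m$, a member of $|mM|$ has multiplicity at least $ma$ on $\Sigma$. The base locus of $|mM|$ is defined over $k_0$, so it misses $\Sigma$. Let $mQ$ be the free part of $|mM|$ on a resolution. Then $w(Q;\Sigma)\ge a$. Since $P+Q\le2M$, we have $Q\le cP$ by \eqref{siu}. This proves (3).
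\end{proof}

\begin{proposition}\label{prop-square}
If $f$ is primitive and $\lambda_1(f)=1$, then $f\times f$ has an invariant function.
\end{proposition}

\begin{proof}
Suppose not. Then $f$ has no invariant function either, and so it has infinite order. Apply Lemma \ref{lem-polarization} with $\kappa$ large.

On $X'\times X'$, put $Q:=\operatorname{pr}_1^*P+\operatorname{pr}_2^*P$. We have $Q^{2d}\le c$. By projecting curves to the factors, we see that $\varepsilon(Q)\ge\varepsilon(P)\ge1/c$. Let $m$ be large and divisible, and put $V:=H^0(mQ)$. Then $R:=\dim V\ge m^{2d}/c$. By Proposition \ref{prop-zero} for $f\times f$, the hypothesis of Lemma \ref{lem-det} holds for the morphisms $\phi_k\times\phi_k$, $|k|\le 2d\kappa$, with some
$$T\le c\,\kappa^{-1/(2d)}m\le m .$$
Let $W$ be the resulting tensor on $X''\times X''$.

The graph $\Gamma_l$ of $f^l$ is invariant under $f\times f$. Fix $|l|\le d\kappa$. We count the conditions for $s\in V$ to have order at least $\tau\le m$ along $\Gamma_l$. Pulling back by $\phi_0\times\phi_l$ turns $\Gamma_l$ into the diagonal of $X''\times X''$. So the number of conditions is at most
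$$\sum_{j<\tau}h^0\big(X'',\Sym^j\Omega_{X''}\otimes\cO(m\phi_0^*P+m\phi_l^*P)\big).$$
By Lemma \ref{lem-slope}, a non-zero section of one of these bundles has order at most $dm+7m\,w(M)\le cm$ at a generic point. So the $j$-th term is at most $c(j+1)^{d-1}m^d$, and the sum is at most $c\tau^dm^d$. We may thus choose $\tau\ge m/c$ for which there are at most $R/2$ conditions.

It follows that $W$ has order at least $R(\tau-T)/2$ along each of these graphs. Restrict $W$ to $\{x\}\times X''$ with $x$ generic, as in Remark \ref{rmk-restrict}. We obtain a non-zero section of $\Omega_{X''}^{\otimes j}\otimes\cN$, with $j\le RT$ and $\cN\le3RmM$. It has order at least $R(\tau-T)/2$ on $\Sigma:=\{f^l(x):|l|\le d\kappa\}$. Lemma \ref{lem-slope}, Lemma \ref{lem-polarization}\,(3) and Proposition \ref{prop-zero} for $f$ give
$$\frac{\tau-T}{2}-dT\le 4m\,w(M;\Sigma)\le c\,\kappa^{-1/d}m .$$
For large $\kappa$, this contradicts $\tau\ge m/c$.
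\end{proof}

\begin{proof}[Proof of Theorem \ref{main-translation}]
Choose a subfield $E=f^*E$ of $\C(X)$ of least positive transcendence degree. The corresponding quotient is primitive, and its dynamical degree is one by the product formula \cite{DN}. By Proposition \ref{prop-square} and Theorem \ref{thm-quoted}\,(3), it has a quotient $(Y,g)$ of positive dimension with $g$ in an algebraic group acting on $Y$. After iteration, the closure of $\langle g\rangle$ is a connected commutative group. It has no invariant function, so it has an open orbit by Rosenlicht's theorem. We take this orbit for $G$.
\end{proof}

\section{Surfaces over a function field}\label{sec-surfaces}

In this section we put the generic fibre of a threefold over a curve into a normal form.

\begin{notation}\label{not-K}
Let $B$ be a smooth projective curve, $K:=\C(B)$, and $g$ an automorphism of $B$ of infinite order. A \emph{$K$-surface} is a smooth projective geometrically integral surface $S$ over $K$, and $\overline S:=S_{\overline K}$. We consider birational self-maps of the scheme $S$ which lie over $g$. Such a map is a $K$-birational map from $S$ to its twist by $g$, so the usual birational geometry of surfaces applies to it.

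Given a nef class $\theta$, an irreducible curve $\Gamma$ is \emph{$\theta$-null} if $\theta\cdot\Gamma=0$.

An automorphism $f$ of $S$ over $g$ is \emph{parabolic} if $f^*|_{\N^1(S)}$ has infinite order and spectral radius one. After iteration, $f^*$ is then a non-trivial unipotent isometry of a hyperbolic lattice. So, for $H$ ample, there are rational classes $\xi$ and $\delta\ne0$ with
\begin{equation}\label{eq-parabolic}
(f^j)^*H\equiv H+j\xi+j^2\delta\qquad(j\in\mathbb Z).
\end{equation}
Letting $j\to\infty$, we see that $\delta$ is nef, that $\delta^2=K_S\cdot\delta=0$, and that periodic curves are $\delta$-null.
\end{notation}

The next lemma is the two-dimensional case of an argument in \cite[Sections 7 and 8]{MMSZZ}.

\begin{lemma}\label{lem-null}
Let $\theta\not\equiv0$ be a nef class on a $K$-surface $S$ with infinitely many null curves. Then $S$ has a fibration over a curve whose fibres are numerically proportional to $\theta$.
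\end{lemma}

\begin{proof}
Any $\rho(\overline S)+1$ null curves on $\overline S$ give a relation $D_1\equiv D_2$ between non-zero effective divisors without common components. Then $D_1^2\ge0$ and $\theta\cdot D_1=0$. By the Hodge index theorem, $\theta^2=0$ and $D_1$ is proportional to $\theta$. Repeating this with new curves, we get infinitely many pairwise disjoint divisors proportional to $\theta$. By \cite[Theorem 1.1]{BPS}, infinitely many pairwise disjoint connected divisors lie in fibres of a morphism onto a curve. A fibre is orthogonal to $\theta$, hence proportional to it. The sum of its Galois conjugates is semi-ample and gives a fibration over $K$.
\end{proof}

\begin{proposition}\label{prop-trichotomy}
Let $X\dashrightarrow B$ be a threefold with geometrically integral generic fibre. Let $f$ be a birational self-map of $X$ over $g$ with $\lambda_1(f)=1$. After iteration, there is a $K$-surface $S$ with function field $\C(X)$ for which one of the following holds.
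\begin{enumerate}
\item $f$ preserves a fibration $S\to C$ onto a smooth projective $K$-curve.
\item $f$ is an automorphism of $S$ which acts trivially on $\N^1(S)$.
\item $f$ is a parabolic automorphism of $S$, and there are finitely many $\delta$-null curves.
\end{enumerate}
\end{proposition}

\begin{proof}
For a $K$-surface $S$ with function field $\C(X)$, write $f=q\circ p^{-1}$, where $p,q:U\to S$ is the minimal resolution of $f$. Choose $S$ with $\rho(U)-\rho(S)$ minimal. Then $f$ is algebraically stable, by the argument of \cite[Theorem 0.1]{DF} and \cite{Bir}, which we recall. Otherwise there is a chain of closed points $x_0\mapsto\dots\mapsto x_l$, with $f^{-1}$ undefined at $x_0$ and $f$ undefined at $x_l$. In a shortest chain the points are distinct, and $f$ is a local isomorphism at $x_0,\dots,x_{l-1}$. Blow up all $l+1$ points. The new map is resolved by blowing up only $l$ points of $U$, which contradicts minimality.

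Thus $u:=p_*q^*$ acts on $\N^1(S)$ compatibly with iteration. For $H$ ample, the numbers $u^nH\cdot H$ grow subexponentially, since $\lambda_1(f)=1$. By Kronecker's theorem, we may assume that the eigenvalues of $u$ are $0$ or $1$. Then $u^nH$ is a polynomial in $n$ for $n\gg1$. Its leading coefficient $\theta\ne0$ is nef and satisfies $u\theta=\theta$. The class $p^*\theta-q^*\theta$ is $p$-exceptional, and its square is zero because $(q^*\theta)^2=\theta^2$. Hence
\begin{equation}\label{eq-theta}
p^*\theta\equiv q^*\theta .
\end{equation}

If there are infinitely many $\theta$-null curves, then Lemma \ref{lem-null} and \eqref{eq-theta} give (1). Assume that there are finitely many. A null curve $\Gamma$ with $K_S\cdot\Gamma<0$ cannot have $\Gamma^2=0$, for a multiple of it would move by Riemann--Roch. So it is an exceptional curve of the first kind. We contract such curves one by one. This preserves \eqref{eq-theta}, and in the end $K_S\cdot\Gamma\ge0$ for every null curve $\Gamma$.

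Suppose that $p$ is not an isomorphism, and let $E$ be the exceptional curve of its last blowup. Then $q(E)$ is a curve, which is null by \eqref{eq-theta}. But $K_S\cdot q_*E\le K_U\cdot E<0$, a contradiction. The same holds for $q$, so $f$ is an automorphism. If $f^*$ has finite order, we get (2). Otherwise $f$ is parabolic. Since $f^*\theta=\theta$, we have $\delta\cdot\theta=0$. So $\delta$ is proportional to $\theta$, and we get (3).
\end{proof}

\begin{lemma}\label{lem-bounded}
In case \textup{(2)}, if the periodic closed points are dense in $S$, then $S$ has infinitely many periodic curves.
\end{lemma}

\begin{proof}
Extend $f$ to an automorphism of the scheme $\overline S$. Its periodic points are dense. After iteration, it fixes a point $x$ and the algebraic equivalence class of an ample line bundle $H$. Consider the map
$$H+\Pic^0(\overline S)\to\Alb(\overline S),\qquad L\mapsto\alb\big(c_1(L)^2-(H^2)[x]\big).$$
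It is a translate of the homomorphism $P\mapsto2\alb(H\cdot P)$, which is an isogeny by the hard Lefschetz theorem. So its zero fibre is finite, non-empty and $f$-stable. An iterate of $f$ therefore preserves a very ample linear system. In the corresponding embedding, each hyperplane spanned by periodic points cuts out a periodic divisor. By density, every periodic point lies on such a divisor. So these divisors have infinitely many components.
\end{proof}

\section{The parabolic case: Proof of Theorem \ref{main-painleve}}

We keep Notation \ref{not-K}. The aim of this section is the following theorem, of which Theorem \ref{main-painleve} is a special case.

\begin{theorem}\label{thm-parabolic}
Let $f$ be a parabolic automorphism over $g$ of a $K$-surface $S$. Suppose that there are only finitely many $\delta$-null curves. Then only finitely many periodic closed points of $S$ lie outside these curves.
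\end{theorem}

\begin{notation}
We may assume \eqref{eq-parabolic}. Let $\pi:X\to B$ be a smooth projective threefold with generic fibre $S$. Let $F$ be a fibre of $\pi$, and let $H$ be ample on $X$. Put
$$L_j:=(f^j)^*H,\qquad A_n:=L_n+L_{-n},\qquad v(n):=\max_{|i|,|j|,|k|\le n}L_i\cdot L_j\cdot L_k .$$
Finitely many of these nef classes always live on a model whose generic fibre is still $S$.

In this section, $c$ denotes positive constants depending only on $(X,f,H)$. By \eqref{eq-parabolic}, for $n\ge1$ we have
\begin{equation}\label{eq-fibre}
A_n|_S\equiv2H+2n^2\delta,\qquad A_n^2\cdot F\ge n^2/c,\qquad L_j\cdot L_k\cdot F\le c\big(1+(j-k)^2\big).
\end{equation}
For a closed point $x\in S$, let $C_x$ be its closure, and let $e_x:=F\cdot C_x$ be its degree. If $x$ is periodic, then $L_j\cdot C_x=H\cdot C_{f^j(x)}$ is bounded independently of $j$.

Finally, $f$ has no invariant function on $X$. Such a function could not lie in $K$, since $g$ has infinite order. So its level curves on $S$ would give infinitely many periodic curves, and these are null.
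\end{notation}

We need three estimates. The first holds at all points outside the null curves, and not only at general ones.

\begin{lemma}\label{lem-fibre}
Let $x_1,\dots,x_N$ be distinct points of $\overline S$ outside the null curves, and let $n^2\ge N$. Then every effective $\R$-divisor $G$ on $\overline S$ satisfies
$$\Big(\sum_i(\mult_{x_i}G)^2\Big)^{1/2}\le c\,\frac{A_n\cdot G}{n}.$$
\end{lemma}

\begin{proof}
By the triangle inequality, we may assume that $G$ is an irreducible curve which is not null. Since $\delta$ is rational, $A_n\cdot G\ge n^2/c$. Put $m_i:=\mult_{x_i}G$. Note that $A_n\cdot K_S$ does not depend on $n$. The adjunction formula and the Hodge index theorem give
\begin{align*}
\sum m_i(m_i-1)&\le G^2+K_S\cdot G+2\le (G+K_S/2)^2+c\\
&\le\frac{\big(A_n\cdot(G+K_S/2)\big)^2}{(A_n|_S)^2}+c\le c\Big(\frac{A_n\cdot G}{n}\Big)^2 .
\end{align*}
Now use $m_i^2\le2m_i(m_i-1)+1$ and $N\le n^2\le c(A_n\cdot G/n)^2$.
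\end{proof}

\begin{lemma}\label{lem-tube}
For each closed point $x\in S$ there is a constant $c_x$ with the following property. Let $n\ge1$, and let $D$ be an integral combination of $F$ and of the $L_j$ with $|j|\le n$. Let $V_i\subset H^0(D)$ be the space of sections of order at least $i$ at $x$. Then
$$\dim V_i/V_{i+1}\le(i+1)\max\{0,\ D\cdot C_x+i(cne_x+c_x)+1\}.$$
\end{lemma}

\begin{proof}
By an \emph{arc} we mean a morphism $\operatorname{Spec}\C[[u]]\to X$ whose generic point maps into $S$. The map $f$ acts on arcs. For two arcs $\alpha,\alpha'$ over the same arc of $B$, let $\langle\alpha,\alpha'\rangle$ be the order of the pullback of the ideal of the diagonal of $X\times_BX$.

Let $\Gamma$ be the graph of $f$. The two pullbacks of that ideal to $\Gamma\times_B\Gamma$ agree over the generic point of $B$. So there is an effective divisor $E$ on $B$ such that
$$\langle f^{\pm1}\alpha,f^{\pm1}\alpha'\rangle\ge\langle\alpha,\alpha'\rangle-\ord_\alpha E .$$
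With $E_n:=\sum_{|k|\le n}(g^k)^*E$, we get $\deg E_n\le cn$ and
\begin{equation}\label{eq-lip}
\langle f^j\alpha,f^j\alpha'\rangle\ge\langle\alpha,\alpha'\rangle-\ord_\alpha E_n\qquad(|j|\le n).
\end{equation}

Let $C$ be the normalization of $C_x$. Let $Y$ be a resolution of $X\times_BC$ which does not change the generic fibre. The curve $C$ is a section of $Y\to C$, so this morphism is smooth along $C$. The conormal bundle $\cN$ of $C$ in $Y$ is an extension of two line bundles. Let $c_x\ge0$ bound their degrees.

For each $p\in C$, blow up the point of the section over $p$ successively $r_p:=\ord_pE_n$ times, and call the result $Y_n$. In local coordinates $(t,z_1,z_2)$ with $C=\{z_1=z_2=0\}$, this replaces $z_i$ by $z_i/t^{r_p}$. So the conormal bundle of $C$ in $Y_n$ is $\cN(E_n)$.

Let $\alpha$ be an arc of $Y_n$ centred at a point of $C$, and let $\alpha'$ be its projection to $C$. Their images in $X$ have contact greater than $\ord_\alpha E_n$. By \eqref{eq-lip}, the arcs $f^j\alpha$ and $f^j\alpha'$ have the same centre for $|j|\le n$. Thus the graph of $f^j:Y_n\dashrightarrow X$ has a single point over each point of $C$. By Zariski's main theorem, these maps are regular near $C$.

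Hence $D$ is a line bundle near $C\subset Y_n$, of degree $D\cdot C_x$ on $C$, and its sections are regular there. Taking leading terms embeds $V_i/V_{i+1}$ in $H^0(C,\Sym^i(\cN(E_n))\otimes D)$. This bundle is filtered by $i+1$ line bundles of degree at most $D\cdot C_x+i(cne_x+c_x)$.
\end{proof}

The third estimate is a relative form of Siu's inequality (cf.~\cite{Yua}).

\begin{lemma}\label{lem-relsiu}
Let $N_1,N_2$ be nef on a model of $X$ with generic fibre $S$, and let $(N_1-N_2)|_S$ be ample. Then for $h\ge0$,
$$\vol(N_1-N_2+hF)\ge3h\,(N_1-N_2)^2\cdot F-3N_1^2\cdot N_2 .$$
\end{lemma}

\begin{proof}
By continuity and homogeneity, we may assume that $N_1$ and $N_2$ are very ample and that $h$ is an integer. Let $Z$ be a sum of $m$ general members of $|N_2|$, and put $\mathcal V:=\pi_*\cO(mN_1-Z)$. For $m\gg1$ we have $\chi(\pi_*\cO(mN_1))\ge0$. The quotient $\pi_*\cO(mN_1)/\mathcal V$ embeds in $\pi_*\cO_Z(mN_1)$. So
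$$\chi(\mathcal V)\ge-h^0(Z,mN_1)\ge-\tfrac12m^3N_1^2\cdot N_2+O(m^2).$$
The rank of $\mathcal V$ is $\frac12m^2(N_1-N_2)^2\cdot F+O(m)$. Now apply Riemann--Roch on $B$ to the twist of $\mathcal V$ by a divisor of degree $mh$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-parabolic}]
Let $O_1,\dots,O_N$ be distinct periodic orbits of closed points outside the null curves. We bound $N$, in two cases according to the growth of $v(n)$.

\smallskip
\emph{Case 1: there is $\eta>0$ such that $v(n)\ge\eta n^4$ for infinitely many $n$.}
For such an $n$, choose $D=L_i+L_j+L_k$ with $|i|,|j|,|k|\le n$ and $D^3\ge\eta n^4$. We have $D^2\cdot F\le cn^2$. By \eqref{siu}, for $n\gg1$ the class $D-hF$ is big for some integer $h\ge\eta n^2/c$. Take a non-zero $s\in H^0(m(D-hF))$.

Let $x$ be a point of one of the orbits, and let $a$ be the order of $s$ at $x$. Lemma \ref{lem-tube} gives
$$m(D\cdot C_x-he_x)+a(cne_x+c_x)+1>0 .$$
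Since $D\cdot C_x$ is bounded independently of $n$, we get $a\ge\eta mn/c$ for $n\gg1$. Apply Lemma \ref{lem-fibre} to the divisor of $s$ on $\overline S$, whose $A_n$-degree is at most $cmn^2$. We obtain $N\le c/\eta^2$.

\smallskip
\emph{Case 2: $v(n)=o(n^4)$.}
We choose integers $l$, $r$, $m$ in this order, each large with respect to the orbits and to the preceding choices. Put
$$n:=lr,\qquad h:=lr^2=n^2/l,$$
$$P:=A_n+hF,\qquad Q:=l^2A_r-(l^2-1)A_0+hF .$$
By \eqref{eq-fibre}, $Q|_S\equiv P|_S\equiv A_n|_S$. The advantage of $Q$ is that it involves only the iterates $f^j$ with $|j|\le r$. Since $v(4n)=o(hn^2)$ for fixed $l$, Lemma \ref{lem-relsiu} applied to $Q$ and to $2P-Q$ gives
\begin{equation}\label{eq-Q}
\vol(Q)\ge hn^2/c,\qquad Q\le2P .
\end{equation}

\emph{Step 1: sections along a generic orbit.}
By \eqref{eq-fibre}, we have $hn^2/c\le P^3\le chn^2$, and $(f^k)^*P\cdot P^2\le chn^2$ for $|k|\le3n$. So $(f^k)^*P\le cP$ in this range, by \eqref{siu}.

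We claim that $\varepsilon(P)\ge n/c$. Let $C$ be a curve through a generic point $y$. If $C$ dominates $B$, then $P\cdot C\ge hF\cdot C\ge n\mult_yC$. Otherwise $C$ lies in the fibre through $y$. An isomorphism $\C\cong\overline K$ over $k_0(B)$ identifies this fibre with $\overline S$, and $y$ is on no null curve. The claim then follows from Lemma \ref{lem-fibre}.

As $(P^3/n)^{1/3}\le c\,l^{-1/3}n$, Proposition \ref{prop-zero} applies with $\kappa=n$. Put $V:=H^0(mQ)$. By \eqref{eq-Q}, $R:=\dim V\ge m^3hn^2/c$, and the hypothesis of Lemma \ref{lem-det} holds for the maps $f^k$, $|k|\le3n$, with some
\begin{equation}\label{eq-T}
T\le c\,l^{-1/3}mn .
\end{equation}
Let $W$ be the resulting tensor.

\emph{Step 2: sections along a periodic orbit.}
Let $e_i:=\sum_{x\in O_i}e_x$ be the number of points of $\overline S$ over $O_i$. Let $x\in O_i$. Since $r$ is large, we have $Q\cdot C_x\le2he_x$ and $n(cre_x+c_x)\le che_x$. Apply Lemma \ref{lem-tube}, with $r$ in place of $n$. For $\tau\le mn$, it shows that vanishing to order $\tau$ on $O_i$ imposes at most $c\,e_i\tau^2mh$ conditions on $V$. So there are at most $R/2$ conditions for some order $\tau_i$ with
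$$\frac{mn}{c\sqrt{e_i}}\le\tau_i\le mn .$$
By \eqref{eq-T} and the choice of $l$, we have $T\le\tau_i/10$ for all $i$. By Lemma \ref{lem-det}, $W$ has order at least $R(\tau_i-T)/2$ on $O_i$.

\emph{Step 3: restriction to $\overline S$.}
By Remark \ref{rmk-restrict}, $W$ gives a non-zero section of $\Omega_{\overline S}^{\otimes j}\otimes\cN$ with the same vanishing, where $j\le RT$ and $\cN\le cRmA_n$. Let $A:=cA_n/n$ on $\overline S$, with $c$ large. By \eqref{eq-fibre}, the classes $A\pm K_S$ have positive square and positive degree on $A$, so they are big. Hence $0\le K_S+A\le2A$. Lemma \ref{lem-slope}, applied over $\overline K\cong\C$, now gives
$$cRm\,A_n\ge\sum_i\ \sum_{x\text{ over }O_i}R\Big(\frac{\tau_i-T}{2}-2T\Big)E_x\ge\sum_i\ \sum_{x\text{ over }O_i}\frac{R\tau_i}{4}E_x .$$
So there is an effective $\R$-divisor $G\equiv cA_n$ on $\overline S$ which, for every $i$, has multiplicity at least $n/(c\sqrt{e_i})$ at each of the $e_i$ points over $O_i$. Each orbit contributes at least $n^2/c$ to the sum of the squared multiplicities. By Lemma \ref{lem-fibre} this sum is at most $cn^2$. Therefore $N\le c$.
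\end{proof}

\begin{proof}[Proof of Theorem \ref{main-painleve}]
Let $S$ be the generic fibre of the family. The equation is an automorphism of $S$ over $g$. It fixes the nef isotropic class $-K_S$, so it is parabolic and $\delta$ is proportional to $-K_S$. No multiple of $-K_S$ moves, so there are finitely many null curves by Lemma \ref{lem-null}. For the same reason, and by adjunction, the null curves of $\overline S$ outside the anticanonical divisor are $(-2)$-curves. The algebraic solutions of the iterates are periodic closed points of $S$. Now apply Theorem \ref{thm-parabolic}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-final}

We use the following observation to follow periodic subvarieties through a change of model.

\begin{lemma}\label{lem-cycle}
Let $\psi:X\dashrightarrow Y$ be a dominant rational map of separated integral schemes. Suppose $\psi\circ f=\sigma\circ\psi$ for an automorphism $\sigma$ of $Y$. Let $z$ be a scheme point of $X$ whose $f$-orbit is well defined and periodic. If $\psi$ is defined at $z$, then $\psi(z)$ is $\sigma$-periodic.
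\end{lemma}

\begin{proof}
If $\psi$ is defined at $f(z')$ for some $z'$ in the orbit, then $\psi=\sigma^{-1}\circ\psi\circ f$ is defined at $z'$. So $\psi$ is defined on the whole orbit, and it is equivariant there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The two alternatives of Conjecture \ref{conj} exclude each other. Suppose that both fail. Then countably many proper periodic subvarieties already have dense union. These subvarieties, $X$ and $f$ are defined over a countable algebraically closed field, which we embed in $\C$. The existence of an invariant function is unaffected by extensions of algebraically closed fields. So we may work over $\C$. We may also replace $f$ by an iterate.

Let $\pi:X\dashrightarrow G$ be as in Theorem \ref{main-translation}. The translation by $a$ has no proper periodic subvariety. By Lemma \ref{lem-cycle}, a periodic subvariety of $X$ either lies in the indeterminacy locus of $\pi$ or dominates $G$. There are only finitely many periodic hypersurfaces, by Theorem \ref{thm-quoted}\,(2). Hence $\dim X=3$, $\dim G=1$, and the periodic curves dominating $G$ are dense in $X$.

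Let $K=\C(B)$ be the algebraic closure of $\C(G)$ in $\C(X)$. The map $f$ induces an automorphism $g$ of $B$ of infinite order. Take $S$ as in Proposition \ref{prop-trichotomy}. The periodic curves above are closed points of the generic fibre of $X\dashrightarrow B$, and we apply Lemma \ref{lem-cycle} to them.

In case (1), the curve $C$ has infinitely many periodic closed points. The fibres over them give infinitely many periodic hypersurfaces of $X$. In case (2), the periodic closed points of $S$ are dense, and Lemma \ref{lem-bounded} again gives infinitely many periodic hypersurfaces. Both conclusions contradict Theorem \ref{thm-quoted}\,(2). In case (3), the periodic closed points of $S$ are dense, which contradicts Theorem \ref{thm-parabolic}.
\end{proof}

\begin{remark}\label{rmk-converse}
For maps without invariant functions, \cite[Conjecture 1.5]{BG} also predicts that $\lambda_1(f)>1$ forces the proper invariant subvarieties to be dense. This is false in dimension three. The automorphism
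$$f(t,x,y)=(t+1,\ y,\ y^2+t-x)$$
of $\mathbb A^3$ has $\lambda_1(f)=2$. We check that it has no proper periodic subvariety $Z$. In particular it has no invariant function, and its proper invariant subvarieties in $\mathbb P^3$ lie at infinity.

Such a $Z$ would dominate the $t$-line. The functions $y_j:=y\circ f^j|_Z$ satisfy
$$y_{j+1}+y_{j-1}=y_j^2+t+j .$$
Suppose that $Z$ is a curve. The branch locus of its normalization over $\mathbb A^1$ is finite and stable under a translation, hence empty. So $y_j\in\C(t)$, and the integers $-\ord_\infty y_j$ are periodic in $j$. At an index where this integer is largest, the right side of the recurrence has a pole of higher order than the left side, which is absurd.

Suppose that $Z$ is a surface, and view it as an affine curve over $\C(t)$. At one of its points at infinity, the pole order of $y_j$ doubles at each step as $j\to+\infty$ or as $j\to-\infty$. This is impossible, because the degree of $y_j$ on this curve is periodic in $j$.
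\end{remark}

\end{document}
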